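\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{problem}{Problem DS}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\uu}{\mathbf u}
\newcommand{\xx}{\mathbf x}
\newcommand{\thw}{\theta_{\rm w}}
\newcommand{\thd}{\theta_{\rm d}}
\newcommand{\tw}{t_{\rm w}}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Detached Shocks and Transonic Flows Past Wedges\\ Beyond the Detachment Angle for the Full Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steady transonic flows with a detached shock are constructed for the two-dimensional full Euler equations, past a finite wedge whose half-angle exceeds the detachment angle. The ratio of the two angles may be any number greater than one, provided that the incoming Mach number is close enough to one. The flow is rotational. It contains a convex shock, a stagnation point, a sonic line from the shoulder of the wedge to the shock, and a centered expansion at the shoulder, and it is obtained up to the limiting Mach line. With the flow angle and the pressure as coordinates, the stream function satisfies a quasilinear equation of mixed type. Its sonic line is unknown, and its coefficients depend on the trace of the solution on the shock polar. A Lipschitz bound is derived from a maximum principle that holds across the sonic line, and a solution is found by a degree argument. Monotonicity of the solution excludes limit lines and permits the return to the physical plane.

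\medskip\noindent\emph{Mathematics Subject Classification:} 35M12, 35R35, 35Q31, 76H05, 76L05.

\noindent\emph{Keywords:} Detached shock, wedge problem, full Euler equations, sonic line, mixed type, free boundary, vorticity.
\end{abstract}

\section{Introduction}

This paper deals with steady supersonic flow onto a symmetric wedge of finite length, governed by the full Euler equations, when the half-angle $\thw$ exceeds the detachment angle $\thd$. No state on the shock polar is then parallel to the face of the wedge, and a curved shock is observed to stand ahead of the vertex. The gas behind its central part is subsonic. It accelerates along the face and becomes supersonic again across a sonic line, which joins the shoulder of the wedge to the shock. See Courant--Friedrichs \cite{CF} and Guderley \cite{Gu}.

For $\thw<\thd$ the theory is well developed. The stability of attached shocks for the full Euler equations was proved by Chen--Zhang--Zhu \cite{CZZ} in the supersonic case, and by Fang \cite{Fa}, Yin--Zhou \cite{YZ} and Chen--Chen--Feldman \cite{CCF} in the transonic case. The last paper covers every weak and every strong transonic shock. For the selection of the weak shock in unsteady potential flow, see Elling--Liu \cite{EL} and Bae--Chen--Feldman \cite{BCF}. The steady results start from a piecewise constant solution, and the flow behind the shock is either entirely subsonic or entirely supersonic. Both features are lost when $\thw>\thd$.

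If the vorticity is neglected, the detached flow is described by a linear problem of mixed type in the hodograph plane. That problem was posed by Frankl' \cite{Fr}, who studied its uniqueness, and by Guderley. It was solved numerically by Vincenti--Wagoner \cite{VW}; see also Bers \cite{Be}. Existence theorems for detached shocks are due to Chen--Christoforou--Jegdi\'c \cite{CCJ}, to Bae--Xiang \cite{BX} at large Mach numbers, and to Elling \cite{El}, who constructed blunt wedges carrying bow shocks of weak type. These three papers concern potential flow, half-angles (at infinity) below $\thd$, and purely subsonic flow behind the shock. Detached shocks for the full Euler equations are discussed as an open problem in \cite{BX2}. Flows that contain sonic lines have been constructed in other settings, for instance in nozzles \cite{Ku,WX} and locally near a prescribed sonic curve \cite{HL,La}.

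Here we solve the finite wedge problem for the full Euler equations, for incoming Mach numbers near one and any ratio $\thw/\thd>1$. The wedge and the uniform incoming flow are prescribed. The shock, the entropy behind it and the sonic line are all unknown. We know of no earlier existence theorem for this problem for the full Euler equations.

We use the flow angle and the pressure as independent variables, a classical device for rotational flow \cite{Se}. This fixes the shock, but the equation remains quasilinear, and it changes type on a curve that depends on the solution. Although the entropy variation is small, it perturbs the principal part of an equation of mixed type, so it cannot be treated as a source term. There are three main ingredients.

First, the derivative of the stream function with respect to the flow angle obeys a maximum principle across the sonic line. In the supersonic part this is a nonlinear version of the principle of Agmon--Nirenberg--Protter \cite{ANP}. It gives a Lipschitz bound, and also the sign that excludes limit lines. Second, this principle requires a bound on the second derivative of the entropy, that is, on the derivative of the shock curvature. We recover that bound from the Lipschitz bound, with exactly the growth near the sonic point of the shock that the principle can tolerate. Third, we let the coefficient that changes sign jump across the sonic line, as in the model equation of Lavrent'ev--Bitsadze \cite{LB}. The supersonic region then acts on the subsonic one through a compact operator, and degree theory applies.

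The main theorem is stated in \S\ref{s2} and reformulated in \S\ref{s3}. The regularized problem and its supersonic part are studied in \S\ref{s4}, and the linear elliptic problem in \S\ref{s5}. Section \ref{s6} contains the uniform estimates, and \S\ref{s7} the degree argument. In \S\ref{s8} we remove the regularization and return to the physical plane.

\section{Mathematical Setup and the Main Theorem}\label{s2}

The steady full Euler equations for $U=(\uu,p,\rho)$, with adiabatic exponent $\gamma>1$, are
\begin{equation}\label{euler}
\nabla\cdot(\rho\uu)=0,\qquad \nabla\cdot(\rho\uu\otimes\uu)+\nabla p=0,\qquad
\nabla\cdot\Big(\rho\uu\Big(\frac{|\uu|^2}2+\frac{\gamma p}{(\gamma-1)\rho}\Big)\Big)=0 .
\end{equation}
We write $\xx=x_1+ix_2$ and $\uu=qe^{i\theta}$. The Mach number is $M=q\sqrt{\rho/(\gamma p)}$. The incoming state $U_\infty$ is constant, with $\theta=0$ and $M_\infty>1$. Behind a shock of inclination $\beta$, the Rankine--Hugoniot conditions preserve the Bernoulli quantity and give
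\begin{equation}\label{RH}
\frac p{p_\infty}=1+\frac{2\gamma(M_n^2-1)}{\gamma+1},\quad
\frac\rho{\rho_\infty}=\frac{(\gamma+1)M_n^2}{2+(\gamma-1)M_n^2},\quad
\tan\theta=\frac{2(M_n^2-1)\cot\beta}{M_\infty^2(\gamma+\cos2\beta)+2},
\end{equation}
where $M_n=M_\infty\sin\beta$. The entropy condition is $M_n>1$. The maximum of $\theta$ in \eqref{RH} is $\thd$.

By symmetry we work in $x_2\ge0$. The vertex of the wedge is the origin $O$, and its shoulder is $P=e^{i\thw}$.

\begin{problem}
Find a shock $\mathcal S$ from a point $H$ of the negative $x_1$-axis to a point $S$, a curve $\mathcal C$ from $P$ to $S$, and a solution $U$ of \eqref{euler} in the domain $\DD$ enclosed by $HO$, $OP$, $\mathcal C$ and $\mathcal S$, such that:
\begin{enumerate}
\item[\rm(i)] the slip condition holds on $HO$ and $OP$;
\item[\rm(ii)] $U_\infty$ and $U$ satisfy the Rankine--Hugoniot and entropy conditions on $\mathcal S$;
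\item[\rm(iii)] between its endpoints, $\mathcal C$ is a Mach line of inclination $\theta+\arcsin(1/M)$, through which the gas leaves $\DD$ with $M>1$.
\end{enumerate}
\end{problem}

The curve $\mathcal C$ is called the limiting Mach line. No characteristic enters $\DD$ through it, and no data are prescribed on it. In particular, the problem involves neither a downstream condition nor the shape of the body behind $P$.

\begin{theorem}[Main Theorem]\label{main}
For every $\gamma>1$ and $\Lambda>2$ there is $M_*>1$ such that, if
\[
1<M_\infty<M_*,\qquad (1+\Lambda^{-1})\thd\le\thw\le\Lambda\thd,
\]
then Problem DS has a solution with the following properties.
\begin{enumerate}
\item[\rm(i)] $U$ is bounded and continuous in $\overline\DD\setminus\{P\}$, $p$ and $\rho$ have positive lower bounds, and $\nabla U$ is bounded outside every neighborhood of $\{O,P\}$.
\item[\rm(ii)] $\mathcal S$ is a strictly convex $C^{1,1}$ curve. The state behind it runs once through the shock polar, from the normal shock at $H$ to the sonic state at $S$. The entropy is strictly monotone across the streamlines.
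\item[\rm(iii)] The sonic set is a Lipschitz arc from $P$ to $S$. It divides $\DD$ into a subsonic part adjacent to $\mathcal S$ and a supersonic part adjacent to $\mathcal C$. On $OP$ the speed increases strictly from zero to the sonic speed.
\item[\rm(iv)] The supersonic part is foliated by Mach lines issuing from $P$. Their limit states at $P$ form a Prandtl--Meyer expansion.
\item[\rm(v)] If $M_\infty\to1$ and $\thw/\thd$ converges, the stand-off distance $|HO|$ tends to a positive limit that depends only on $\lim\thw/\thd$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), every strong and every weak transonic shock state for this $U_\infty$ occurs on $\mathcal S$. Part (v) is the transonic similarity law for the stand-off distance.
\end{remark}

\begin{remark}
The threshold $M_*$ is not explicit. We do not prove uniqueness, and we do not construct the purely supersonic continuation behind $\mathcal C$, which depends on the afterbody.
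\end{remark}

\section{The Problem in Hodograph Coordinates}\label{s3}

We fix the Bernoulli quantity at its upstream value and let the entropy be a function of the stream function $\psi$. Let $p_*(\psi)$ be the sonic pressure on a streamline, so that
$p/p_*=\big((\gamma+1)/(2+(\gamma-1)M^2)\big)^{\gamma/(\gamma-1)}$. Set
\begin{gather*}
\omega=\sqrt{M_\infty^2-1},\qquad \mu=\frac{\gamma\omega^2}{\gamma+1},\qquad
t=\frac{(\gamma+1)(\thw-\theta)}{\omega^3},\qquad \tw=\frac{(\gamma+1)\thw}{\omega^3},\\
\sigma=\frac1\mu\log\frac p{p_*(0)},\qquad E(\psi)=\frac1\mu\log\frac{p_*(\psi)}{p_*(0)},\qquad s=\sigma-E(\psi).
\end{gather*}
Here $p_*(0)$ is the value behind the normal shock. The quantities $M$, $q$ and $K:=(1-M^2)/(\omega^2M^4)$ are functions of $s$ alone, and $q'/q=-\mu/(\gamma M^2)$. The flow is subsonic for $s>0$. As $\omega\to0$, $K(s)\to s$ smoothly on bounded intervals.

For $\psi=\psi(t,\sigma)$, write $w=\psi_t$ and $\chi=\psi_\sigma$, and consider
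\begin{equation}\label{hod}
(qK\psi_t)_t+(q\psi_\sigma)_\sigma+(q'-\mu q)\psi_\sigma=0,
\end{equation}
with coefficients evaluated at $s=\sigma-E(\psi)$.

\begin{lemma}\label{forms}
Let $E$ be Lipschitz, and let $\psi$ be a Lipschitz weak solution of \eqref{hod}. Then
\begin{equation}\label{dx}
d\xx=\frac{qe^{i\theta}}{\gamma p}\big(\omega(\chi\,dt-Kw\,d\sigma)+iM^{-2}d\psi\big)
\end{equation}
is a closed form, and the Jacobian of $\xx(t,\sigma)$ is a positive multiple of $\chi^2+Kw^2$. Wherever $\xx$ is bi-Lipschitz, $U(\xx)$ solves \eqref{euler}.
\end{lemma}

\begin{proof}
Regard $q$ as a function of $(p,\psi)$, with partial derivatives $q_p=-1/(\rho q)$ and $q_{pp}=-(1-M^2)/(\rho^2q^3)$. Let $\varpi=-q\psi_p\,d\theta-q_{pp}\psi_\theta\,dp$. Then \eqref{dx} reads $d\xx=e^{i\theta}(\varpi-iq_p\,d\psi)$, and \eqref{hod} reads $d\varpi=-q_p\,d\theta\wedge d\psi$. Moreover
\[
d\theta\wedge\varpi=dq_p\wedge d\psi,\qquad dp\wedge\varpi=q\,d\theta\wedge d\psi .
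\]
These identities show that $d\xx$ and the momentum flux $qe^{i\theta}d\psi-ip\,d\xx$ are closed. The mass flux is $d\psi$, and the energy flux is a constant multiple of it. The Jacobian follows from \eqref{dx}.
\end{proof}

\subsection{The shock polar}
Parametrize \eqref{RH} by $\xi=\omega^{-1}\cot\beta$, so that $M_n^2-1=\omega^2(1-\xi^2)/(1+\omega^2\xi^2)$. This defines functions $t(\xi)$, $\sigma(\xi)$, $E_\Gamma(\xi)$ and $s(\xi)=\sigma(\xi)-E_\Gamma(\xi)$. The entropy jump increases with $M_n$ and is of third order in $M_n^2-1$. Hence $E_\Gamma$ is even, $E_\Gamma(0)=0$, and
\begin{equation}\label{EG}
0<E_\Gamma'(\xi)\le C\omega^4\xi,\qquad |E_\Gamma''(\xi)|\le C\omega^4\qquad(0<\xi<1).
\end{equation}
The form \eqref{dx} is parallel to $e^{i\beta}$ along the polar exactly when
\begin{equation}\label{bc}
b_1w=b_2\chi,\qquad b_1=\kappa t_\xi+K\sigma_\xi,\quad b_2=t_\xi-\kappa\sigma_\xi,\quad \kappa=\frac{\cot(\beta-\theta)}{\omega M^2}.
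\end{equation}
By \eqref{RH}, these functions converge smoothly as $\omega\to0$ to
\begin{equation}\label{polar}
t=\tw-2\xi(1-\xi^2),\quad s=\sigma=1-2\xi^2,\quad\kappa=\xi,\quad b_1=2\xi(7\xi^2-3),\quad b_2=2(5\xi^2-1).
\end{equation}
Thus $\tw$ stays in a compact subset of $(\frac4{3\sqrt3},\infty)$.

Let $\Gamma$ be the arc $(t(\xi),s(\xi))$ from $H$, where $\xi=0$, to $S=(t_S,0)$, where $\xi=\xi_S\approx1/\sqrt2$. For small $\omega$, \eqref{polar} has the following consequences:
\begin{itemize}
\item $t\ge t_0>0$ on $\Gamma$, with $t_0$ depending only on $\Lambda$;
\item $b_2t_\xi+b_1s_\xi\ge c>0$, so that \eqref{bc} is oblique;
\item $\arg(b_2+ib_1)$ has a continuous branch with values in $[-\pi,\pi/2)$, equal to $-\pi$ at $H$ and positive at $S$.
\end{itemize}

\subsection{The domain}
We write $\Psi(t,s)=\psi(t,\sigma)$. Then
\begin{equation}\label{n}
(\Psi_t,\Psi_s)=n\,(w,\chi),\qquad n=1+E'\Psi_s=(1-E'\chi)^{-1}.
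\end{equation}
The factor $n$ will be close to one. The boundaries are fixed in the $(t,s)$-plane, while most estimates are made in the $(t,\sigma)$-plane.

Let $B=(0,0)$ and $I=(0,t_S)\times\{0\}$. The subsonic domain $\Omega$ in the $(t,s)$-plane is bounded by the \emph{wall} $t=0$, by $I$, by $\Gamma$, and by the \emph{axis} $t=\tw$ above $H$. It extends up to the stagnation value of $s$. The supersonic domain $\TT$ is the triangle below $I$, bounded by a characteristic $\Gamma_-$ from $B$ and a characteristic $\Gamma_+$ ending at $S$. We denote the traces of $\Psi$ on $I$ and $\Gamma$ by $\tau(t)$ and $\Psi_\Gamma(\xi)$. The boundary conditions are
\begin{equation}\label{BC}
\Psi=0\ \text{ on the wall, the axis, $\Gamma_-$ and at stagnation},\qquad
b_1\Psi_t=b_2\Psi_s\ \text{ on }\Gamma,\qquad\Psi(S)=1.
\end{equation}
The last condition fixes the unit of length. The entropy is determined by
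\begin{equation}\label{couple}
E(\Psi_\Gamma(\xi))=E_\Gamma(\xi).
\end{equation}
After odd reflection of $\Psi$ across the axis, $H$ is a regular point of the oblique boundary. We use this without further comment.

\section{The Regularized Problem and Its Supersonic Part}\label{s4}

Let $K_\ve=K+\ve\operatorname{sgn}s$. Let $E$ be smooth and nondecreasing, with $E(0)=0$ and $E'$ supported in $[\ve,1-\ve]$. The \emph{regularized problem} asks for $\Psi$, of class $C^1$ across $I$, that satisfies \eqref{BC} and solves \eqref{hod} with $K_\ve$ in place of $K$ in each of $\Omega$ and $\TT$. That is,
\begin{equation}\label{reg}
K_\ve\psi_{tt}+\psi_{\sigma\sigma}=\mathcal F:=-a_0\chi+E'(a_1w^2+a_2\chi^2),
\end{equation}
where $a_2=q'/q$, $a_0=2a_2-\mu$ and $a_1=K'+a_2K_\ve$. In the $(t,s)$-plane this becomes
\begin{multline}\label{regs}
K_\ve\big(\Psi_{tt}-2E'w\Psi_{ts}+(E'w)^2\Psi_{ss}\big)+n^{-2}\Psi_{ss}+a_0\Psi_s\\
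=E''\Psi_s(K_\ve w^2+\chi^2)+nE'(a_1w^2+a_2\chi^2).
\end{multline}
We call a solution \emph{$(N,\delta)$-admissible} if, in $\Omega\cup\TT$,
\begin{enumerate}
\item[(A1)] $(1+\sqrt{K_+})|\Psi_t|+|\Psi_s|\le N$;
\item[(A2)] $1-\Psi\ge N^{-1}\min\{1,\operatorname{dist}(\cdot,S)\}$;
\item[(A3)] $\tau'\ge0$ and $\Psi_\Gamma'\ge N^{-1}$;
\item[(A4)] $E'\le\delta$ and $|E''(\psi)|\le\delta/(1-\psi)$ for $0\le\psi<1$.
\end{enumerate}

Constants $c,C$ depend only on $\gamma$ and $\Lambda$, and $C_N$ depends also on $N$. The symbol $o(1)$ denotes a quantity bounded by $C(\omega+\ve)+C_N\delta$. We always take $\delta,\omega,\ve$ small, depending on $N$. In every estimate below, $N$ enters only through terms that contain $E'$ or $E''$. \emph{Thus, when $E\equiv0$, the estimates require only $\tau'\ge0$ and $\Psi_\Gamma'\ge0$ in place of {\rm(A1)--(A4)}.}

Put $\varrho=\ve+\min\{1,\operatorname{dist}(\cdot,S)\}$. For bounded $s$, (A2), (A4) and the support of $E'$ give
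\begin{equation}\label{rho}
|E''(\psi)|\le C_N\delta/\varrho,\qquad |K_\ve|\le C\varrho .
\end{equation}
Differentiating \eqref{reg} in $t$, we obtain
\begin{equation}\label{weq}
\LL w=Vw,\quad |V|\le \frac{C_N\delta}\varrho,\qquad
\LL:=K_\ve\partial_t^2+\partial_\sigma^2-E'(K'+2a_1)w\,\partial_t+(a_0-2E'a_2\chi)\partial_\sigma .
\end{equation}

In $\TT$, set
\[
k=\sqrt{-K_\ve},\qquad D_\pm=\partial_\sigma\pm k\partial_t,\qquad Z_\pm=D_\pm\psi=\chi\pm kw .
\]
The side $\Gamma_\pm$ is tangent to $D_\pm$. The $D_+$-characteristics run from $\Gamma_-$ up to $I$, and $k$ decreases along them. Also $|\sigma|\le C$ in $\TT$. Since $D_+k=-K'(1-E'Z_+)/(2k)$, equation \eqref{reg} gives
\begin{equation}\label{Z}
D_+Z_-=\mathcal F-wD_+k=(1+o(1))\frac w{2k}+o(1)Z_-,\qquad Z_-=0\ \text{ on }\Gamma_- .
\end{equation}
Let $h$ be the trace of $Z_-$ on $I$. By \eqref{n}, the $C^1$ matching on $I$ amounts to
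\begin{equation}\label{match}
(1-E'h)\Psi_s-\sqrt\ve\,\Psi_t=h\qquad\text{on the subsonic side of }I .
\end{equation}

\begin{lemma}\label{goursat}
Fix $\ve>0$ and $\alpha\in(0,1)$. Given $E$ and $\tau\in C^{1,\alpha}(\bar I)$ with $\tau(0)=0$, consider \eqref{reg} in $\TT$, with $\psi=\tau$ on $I$ and $\psi=0$ on $\Gamma_-$.

For $E\equiv0$ this problem has a unique $C^1$ solution. In general, if it has a $C^1$ solution satisfying {\rm(A1)} and {\rm(A4)}, then it has a unique one for all nearby data. The solution and $h$ depend continuously on the data in $C^1$, $h$ is locally bounded in $C^{1,\alpha}(\bar I)$, and $h(0)=0$. Under {\rm(A1)}, $\|h\|_{C^1}$ is bounded in terms of $N,\ve,E$. The function $D_-w$ is continuous in $\overline\TT$, and $h$ is locally as smooth as $\tau$.
\end{lemma}

\begin{proof}
Label a $D_-$-characteristic by the value $X$ of $t$ at which it leaves $I$. Label a $D_+$-characteristic by the value $Y$ of $-\sigma$ at which it leaves $\Gamma_-$. Then $t_X=k\sigma_X$, $t_Y=-k\sigma_Y$, and
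\[
(k\sigma_X)_Y+(k\sigma_Y)_X=0,\qquad
(qk\psi_X)_Y+(qk\psi_Y)_X=(\mu q-q')k(\sigma_X\psi_Y+\sigma_Y\psi_X).
\]
For $W=(\sigma,\psi)$ this has the form $W_{XY}=\mathcal B(W)(W_X,W_Y)$, with $\mathcal B$ smooth in $W$ and bilinear in $(W_X,W_Y)$. Also $W(0,Y)=(-Y,0)$. On $I$, written as $Y=Y_0(X)$, we have
\[
Y_0'=\frac{E'\tau'-\ve^{-1/2}}{2\sigma_Y},\qquad W_X=(E'\tau',\tau')-W_YY_0' .
\]
Thus $W_X(X,\cdot)$ is obtained from $W(X,\cdot)$ by solving a linear ordinary differential equation in $Y$, with no loss of derivatives. For each $m\ge3$, we get an ordinary differential equation in $X$ for $(W(X,\cdot),Y_0)\in C^m\times\mathbb R$. Its right side is locally Lipschitz, and $\tau'(X)$ enters only as a parameter. (The values of $W$ for $Y<Y_0(X)$ do not influence the others and can be reset at will.)

While $\nabla\psi$ is bounded, $(\log|\sigma_Y|)_X=O(\sigma_X)$ and $(\log\sigma_X)_Y=O(\sigma_Y)$. Hence $\sigma_X$ and $-\sigma_Y$ stay between positive constants, and the higher $Y$-derivatives satisfy linear equations. The assertions follow from the Picard theorem and the formula $h=(\psi_Y/\sigma_Y)(X,Y_0(X))$.
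\end{proof}

By this lemma and elliptic regularity, the solutions constructed below are smooth on each side of $I$, up to the boundary, away from $S$ and $\Gamma_-$. At $B$, \eqref{match} and $\Psi_s=0$ give $\tau'(0)=0$. Then $\nabla\psi=0$ on all of $\Gamma_-$, since $Z_+$ satisfies a homogeneous linear equation there.

We now come to the maximum principle in $\TT$. Direct calculation gives
\[
\LL=D_+D_--(A_0+A_1w)D_++A_2D_-,
\]
where
\[
A_0=\frac{K'(1-E'Z_-)}{4k^2}-\frac{a_0}2+E'a_2Z_-,\qquad
A_1=E'\Big(\frac{a_1}k+a_2k\Big),\qquad A_2=\frac{1+o(1)}{4k^2}.
\]
The point of this splitting is that $A_0$ and $A_1$ contain $\nabla\psi$ only through $Z_-$, whose $D_+$-derivative is known. By \eqref{rho} and \eqref{Z},
\begin{equation}\label{A}
A_0=\frac{1+o(1)}{4k^2},\qquad D_+A_0=\frac{1+o(1)}{4k^4},\qquad k|A_1|+k^3|D_+A_1|\le C_N\delta .
\end{equation}

\begin{lemma}\label{comp}
Let $v=\Phi-w$, where $|\Phi|+k|\nabla\Phi|\le C_N$, and put
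\[
Q=\tilde Av-D_-v,\qquad \tilde A=A_0+A_1(\Phi-v/2).
\]
If $\LL v\le0$ in $\TT$, $v\ge0$ on $I$ and $Q\ge0$ on $\Gamma_-$, then
\begin{equation}\label{Q}
v\ge0,\qquad Q\ge0,\qquad D_+Q+A_2Q\ge-\LL v\qquad\text{in }\TT .
\end{equation}
If $E\equiv0$, this holds for arbitrary $v$, with $\tilde A=A_0$.

If $\tau'\ge0$, then $w\ge0$ and $D_-w\le(A_0+A_1w/2)w$ in $\TT$, and for every $\varkappa>0$
\begin{equation}\label{Zb}
c\psi\le Z_-\le Z_+,\qquad Z_-\le C\varkappa\,\mathbf 1_{\{k<\varkappa\}}\sup_\TT w+C\varkappa^{-2}\psi .
\end{equation}
These statements also hold in the smaller triangle cut off by any $D_+$-characteristic.
\end{lemma}

\begin{proof}
The terms containing $D_+v$ cancel in $D_+Q$. What remains is
\[
D_+Q+A_2Q=\mathcal Pv-\LL v,\qquad
\mathcal P=A_2\tilde A+D_+A_0+D_+(A_1\Phi)-\tfrac12vD_+A_1=\frac{5+o(1)}{16k^4}>0 .
\]
Integrate this equation from $\Gamma_-$, and integrate $-D_-v+\tilde Av=Q$ from $I$. The result is a linear Volterra system for $(v,Q)$ with nonnegative kernels and data. This proves \eqref{Q}.

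The same calculation applies to $v=w$ with $\tilde A=A_0+A_1w/2$. Here $Q=0$ on $\Gamma_-$, and $\LL v=Vv$ is absorbed because $\mathcal P-V>0$. Thus $w\ge0$ and $Q\ge0$.

Now \eqref{Z} gives $0\le Z_-\le Z_+$. Since $w/(2k)=(Z_+-Z_-)/(4k^2)$, it also gives $D_+Z_-+CZ_-\ge cD_+\psi$, whence $Z_-\ge c\psi$. Finally, $Z_-\le C\int w\,d\sigma/k$ along the $D_+$-characteristic. The part where $k<\varkappa$ has $\int d\sigma/k\le C\varkappa$. On the rest, $w/k\le\varkappa^{-2}D_+\psi$.
\end{proof}

\section{Linear Boundary Value Problem for Iterations}\label{s5}

In this section $\omega$ and $\ve$ are fixed, and constants may depend on them. In $\Omega$, let $\eta=\int_0^s\sqrt{K_\ve}$, so that stagnation corresponds to $\eta=\infty$. Let $\nu=1/(2\tw)$. For $E\equiv0$, equation \eqref{regs} becomes $\Psi_{tt}+\Psi_{\eta\eta}+g(\eta)\Psi_\eta=0$, where $g=O(M^2)$ decays exponentially. The \emph{model problem} is
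\begin{equation}\label{model}
\Psi_{tt}+\Psi_{\eta\eta}+g\Psi_\eta=f\ \text{ in }\Omega,\qquad \sqrt\ve\,(\Psi_\eta-\Psi_t)=h\ \text{ on }I,
\end{equation}
together with the conditions in \eqref{BC} that concern $\Omega$.

\begin{lemma}\label{lin}
There is $\alpha_0\in(0,\frac12]$ with the following property. Let $f$ be bounded and supported in a fixed compact subset of $\overline\Omega\setminus\{B,H,S\}$, and let $h\in C^1(\bar I)$ with $h(0)=0$. Then the model problem has a unique solution with $e^{2\nu\eta}\Psi\in C^{1,\alpha_0}(\overline\Omega)$ in the variables $(t,\eta)$. Moreover $\tau'/\sqrt t\in C(\bar I)$. Both functions depend continuously on $(f,h)$ in these norms.
\end{lemma}

\begin{proof}
Let $\zeta=t+i\eta$ and $F=\Psi_t-i\Psi_\eta$. Then
\[
2F_{\bar\zeta}=g\Im F+f,\qquad F(\infty)=0,\qquad \Im(e^{-i\vartheta}F)=-\frac h{\sqrt{2\ve}}\mathbf 1_I\ \text{ on }\partial\Omega .
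\]
Here $\vartheta$ equals $0$ on the wall, $-\pi/4$ on $I$, $-\arg(b_2+ib_1/\sqrt{K_\ve})$ on $\Gamma$, and $\pi$ on the axis. Conversely, such an $F$ determines $\Psi=\Re\int_B F\,d\zeta$.

Map $\Omega$ conformally onto the unit disc, with variable $z$. The transformed coefficient $g$ lies in $L^p$ for some $p>2$. Counterclockwise, $\vartheta$ jumps by $-\pi/4$ at $B$, by $-\pi a$ at $S$, where $0<a<\frac14$, and by $-\pi$ at $\infty$. The holomorphic function whose argument is the bounded harmonic extension of $\vartheta$ is therefore
\[
F_*=(z-z_B)^{1/4}(z-z_S)^a(z-z_\infty)F_1,
\]
with $F_1$ H\"older continuous and nonzero on the closed disc.

We use two classical facts. First, for $G\in L^p$ the equation $\phi_{\bar z}=G$ has a solution that is real on the circle and satisfies $\|\phi\|_{C^{1-2/p}}\le C\|G\|_{L^p}$ \cite{Ve}. Second, suppose that a density is $|z-z_0|^{-b}$ times a piecewise H\"older function, with $0<b<1$. Then $(z-z_0)^b$ times its Cauchy integral is H\"older continuous near $z_0$ \cite[Ch.~4]{Mu}. When $g=0$, these facts and the Schwarz formula for $F/F_*$ give H\"older continuous solutions for all data, unique up to real multiples of $F_*$. The term $g\Im F$ is compact, so the problem has index one.

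Apply the first fact with $G$ equal to the transformed quotient $g\Im F/(2F)$. This gives
\begin{equation}\label{sim}
F=e^\phi F_*F_0,\qquad \phi\text{ real on the circle},\qquad F_0\text{ holomorphic off }\operatorname{supp}f .
\end{equation}
For zero data, $F_0$ is real on the circle and its singularities have order less than one, so it is a real constant. A nonzero element of the kernel is thus real and nonzero on the wall. Hence the kernel is one-dimensional, and the problem is solvable for all data. By the maximum principle and the Hopf lemma, a nonzero element of the kernel has $\Psi(S)\ne0$. So $\Psi(S)=1$ selects exactly one solution.

Near $z_\infty$, $F_0$ is bounded, so $F=O(e^{-\pi\eta/\tw})$. Near $B$ we have $|F_*|\asymp|\zeta|^{1/2}$, and the boundary values of $\Im F_0$ are H\"older continuous and vanish at $B$. Thus $F_0$ is H\"older continuous there, which gives the assertion on $\tau'/\sqrt t$.
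\end{proof}

\begin{lemma}\label{corner}
In Lemma \ref{lin}, suppose that $\Psi>0$ in $\Omega$ and $h\le C\tau$ near $B$. Then $\lim_{t\to0}\tau'/\sqrt t>0$.
\end{lemma}

\begin{proof}
Write $t=R\sin\varphi$ and $\eta=R\cos\varphi$, and let
$v=R^{3/2}\sin\frac{3\varphi}2+R^{7/4}\sin\frac{5\varphi}3$.
For $R\le R_0$ small, $v$ is a subsolution of the homogeneous equation and vanishes on the wall. On $I$ we have $v_\eta-v_t\ge\frac12R^{3/4}$, which exceeds any fixed multiple of $v$. By the Hopf lemma, $\Psi_t>0$ on the wall and $\tau>0$ near $B$. Hence $\Psi\ge cv$ on $R=R_0$. The maximum principle extends this to $R\le R_0$, so $\tau\ge ct^{3/2}$.
\end{proof}

\begin{lemma}\label{start}
For $E\equiv0$, the regularized problem has exactly one solution. It satisfies $\tau'\ge0$ and $\Psi_\Gamma'>0$. Moreover $F\ne0$ in $\overline\Omega\setminus\{B\}$, and $\arg F$ has a branch with values in $[-\pi/2,3\pi/2]$ that equals $\vartheta$ on the wall, $\Gamma$ and the axis.
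\end{lemma}

\begin{proof}
Replace $h=h[\tau]$ in \eqref{model} by $\lambda h[\tau]$, with $0\le\lambda\le1$ and $f=0$. Suppose that $\Psi$ has a positive maximum $m$ at a point of $I$. Lemma \ref{comp}, applied to $v=m-\psi$, gives $h\ge0$ there, contrary to the Hopf lemma. Thus nonzero extrema occur only at $S$. By Lemmas \ref{goursat} and \ref{lin} and the Fredholm alternative, there is a unique solution. It is continuous in $\lambda$ and positive in $\Omega$.

Let $\mathcal J$ be the set of $\lambda$ for which $\tau'\ge0$. It is closed. It contains $0$, because $F_0$ in \eqref{sim} is then a positive constant. For $\lambda\in\mathcal J$, \eqref{Zb} and Lemma \ref{corner} give
\begin{equation}\label{open}
F_0(z_B)>0,\qquad h>0\ \text{ on }(0,t_S].
\end{equation}
These inequalities persist for nearby $\lambda$. Indeed, the first gives $\tau'>0$, and hence $h>0$, on a fixed interval next to $B$. On the rest of $I$, $h>0$ by continuity. We show that \eqref{open} implies all the conclusions of the lemma when $\lambda>0$. Then $\mathcal J$ is open, and the proof is complete.

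The function $F_0$ lies in the Hardy space $H^1$, with $\Im F_0<0$ on $I$ and $\Im F_0=0$ on the complementary arc. So $\Im F_0<0$ in the disc. By the Hopf lemma and the Cauchy--Riemann equations, $F_0$ decreases along that arc from $S$ to $B$. It is therefore positive there. Hence $F\ne0$, and $\arg F$ is bounded and equals $\vartheta$ on that arc. In particular $\Psi_\Gamma'>0$. On $I$ we have $-5\pi/4<\arg F<-\pi/4$.

The function $w=\Re F$ solves the same equation as $\Psi$. It vanishes on the boundary of $\{\arg F>3\pi/2\}$, a relatively compact subset of $\Omega$, so this set is empty. It also vanishes on the boundary of $\{\arg F<-\pi/2\}$, except at the points of $I$ where $w<0$. If that set were nonempty, $w$ would attain its minimum $-m<0$ over the set at a point of $I$, with $w_\sigma>0$ on the subsonic side. Lemma \ref{comp} for $v=w+m$ gives $w_\sigma\le0$ on the supersonic side, that is, $h'\le0$. But on the subsonic side $w_\sigma=\chi_t=\lambda h'$ at this point, a contradiction.
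\end{proof}

\section{Key Estimates}\label{s6}

In this section $\Psi$ is $(N,\delta)$-admissible, or it is the solution of Lemma \ref{start}. Constants are again independent of $\omega$ and $\ve$. By (A3) and the maximum principle, $0\le\Psi\le1$.

\subsection{Lipschitz estimates}

\begin{lemma}\label{lip}
Condition {\rm(A1)} holds with $C$ in place of $N$, and $|\Psi_t|+|\Psi_\eta|\le Ce^{-2\nu\eta}$ for $s\ge1$. There is $s_1>0$, depending only on $\gamma$ and $\Lambda$, such that for every $t_1\in(0,t_S)$
\begin{equation}\label{low}
\chi\ge c\,\tau(t_1)(t-t_1)-Cs\qquad\text{in }\Omega_1:=\Omega\cap\{s<s_1\}.
\end{equation}
\end{lemma}

\begin{proof}
The number $s_1$ is chosen in Step 2, independently of Step 1.

\smallskip
\textbf{Step 1. Away from the sonic line.} For $s\ge s_1/2$, the quantities $(\log K_\ve)_\eta$, $(\log q)_\eta$ and $g$ are $O(\eta^{-1}+\omega^3)$. In particular $\sqrt K\le Ce^{\nu\eta}$. By (A1) and \eqref{rho}, equation \eqref{regs} can be written in the variables $(t,\eta)$ as a homogeneous linear equation without zeroth-order term. Its coefficients differ from those of \eqref{model} by $o(1)$. For large $\eta$, $e^{-2\nu\eta}\cos3\nu(t-\tw/2)$ is a positive supersolution, so $\Psi\le Ce^{-2\nu\eta}$. The local $W^{2,4}$ estimates for Dirichlet and oblique conditions \cite{GT,Li} give the stated bounds for $s\ge s_1$.

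\smallskip
\textbf{Step 2. A barrier.} On $\Gamma$ near $S$, write the tangent as $\partial_\sigma-j\partial_t$, and write \eqref{bc} as $\chi=\Pi w$. At $S$, \eqref{polar} gives $j=\sqrt2/4+o(1)$ and $\Pi=\sqrt2/6+o(1)$. Differentiate $\chi=\Pi w$ along $\Gamma$, and use $\chi_t=w_\sigma$ and $\chi_\sigma=\mathcal F-K_\ve w_t$. This yields two forms of the same relation:
\begin{align}
(\Pi j-K_\ve)w_t-(j+\Pi)w_\sigma&=\Pi'w-\mathcal F=O(w),\label{bw}\\
(j+\Pi)\chi_t+(\Pi j/K_\ve-1)\chi_\sigma&=-\Pi'w+\Pi j\mathcal F/K_\ve .\label{bchi}
\end{align}
The derivative in \eqref{bw} points into $\Omega$, and the one in \eqref{bchi} points out of $\Omega$. Set
\[
r=\ve+t_S-t+\tfrac1{10}\big(E(1)-\sigma\big),\qquad \Phi_0=C_1-\sigma^2+c_1\sqrt r .
\]
For small $s_1$ we have $r\asymp\varrho$ in $\Omega_1\cup\TT$. Also
\[
\LL\sqrt r=-\tfrac14\big(\tfrac1{100}+K_\ve\big)r^{-3/2}+o(1)r^{-1/2},
\]
and $r\ge c$ where $K_\ve\le-\frac1{200}$. Hence, for small $c_1$,
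\begin{equation}\label{Phi}
\LL\Phi_0\le-c/\varrho\qquad\text{in }\Omega_1\cup\TT .
\end{equation}
Since $r\ge c$ on $\Gamma_-$, we can fix $C_1$ so that $\Phi_0\ge1$ in $\Omega_1\cup\TT$ and $A_0\Phi_0\ge D_-\Phi_0$ on $\Gamma_-$. Because $\Pi j>(j+\Pi)/10$ at $S$, the derivative in \eqref{bw}, applied to $\Phi_0$, is at most $-cr^{-1/2}$ near $S$.

Let $m=\max\{1,\sup_{\Omega_1\cup\TT}w\}$ and
\[
\Phi=C_0+\frac{m\,\Phi_0}{4\sup\Phi_0},\qquad v=\Phi-w ,
\]
where $C_0\ge0$ is the least constant for which $v\ge0$ in $\Omega_1$. Fix $s_1\le1$ so small that the derivative in \eqref{bw}, applied to $v$, is negative on $\Gamma\cap\partial\Omega_1$. By \eqref{weq} and \eqref{Phi}, $\LL v\le-c/\varrho$. Therefore \eqref{Q} holds in $\TT$.

\smallskip
\textbf{Step 3. The bound for $w$.} We claim that $C_0\le\max\{w(S),\sup_{s=s_1}w\}$. Otherwise $v$ vanishes at a point of $\overline{\Omega_1}$ with $s<s_1$, different from $S$ and $B$. This point is not in $\Omega_1$ or on $\Gamma$, by Step 2. It is not on the wall, where $w_t=0$ and $\Phi_t<0$. So it lies on $I$.

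In the $(t,\sigma)$-plane, $I$ has slope $\ell=E'\tau'\le C_N\delta$. Let superscripts $\pm$ denote the limits from $\pm s>0$, and let brackets denote jumps. At the point in question,
\[
v_t^\pm=-\ell v_\sigma^\pm,\qquad v_\sigma^+>0,\qquad Q=-(1+\sqrt\ve\,\ell)v_\sigma^-\ge0,
\]
where the second relation is the Hopf lemma. Since $\nabla\psi$ is continuous, $[w_\sigma]=-\ell[\psi_{\sigma\sigma}]$. By \eqref{reg}, $|[\psi_{\sigma\sigma}]|\le\ve(|w_t^+|+|w_t^-|+C_N)$. It follows that
\begin{equation}\label{jump}
v_\sigma^++Q\le C_N\,\ell\,\ve\,\varrho^{-1/2}.
\end{equation}
Thus $\ell\ne0$, and so $\psi\ge\ve$ at the point. The $D_+$-characteristic ending there then has length at least $\ve/C_N$. On a final piece of that length, $A_2\le C/\ve$ and $\varrho$ changes by a bounded factor. Hence \eqref{Q} gives $Q\ge\ve/(C_N\varrho)$. This contradicts \eqref{jump} for small $\delta$, and proves the claim.

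Consequently $m\le w(S)+C+m/4$. At $S$, \eqref{bc} and \eqref{Zb} give
\[
(\Pi-\sqrt\ve)\,w(S)=Z_-(S)\le C\varkappa m+C\varkappa^{-2}.
\]
Choosing $\varkappa$ small, we get $m\le C$. By \eqref{Zb}, $\nabla\psi$ is bounded in $\TT$. Also $w\ge-C$ in $\Omega_1$. Indeed, $w+\Phi_0$ has no interior minimum, and $w\ge0$ on $I$, on the wall and on $\Gamma\cap\partial\Omega_1$.

\smallskip
\textbf{Step 4. The bounds for $\chi$.} Differentiate \eqref{reg} in $\sigma$ and substitute $w_t=(\mathcal F-\chi_\sigma)/K_\ve$. By \eqref{rho}, in $\Omega_1$,
\[
\mathcal M\chi:=K_\ve\chi_{tt}+\chi_{\sigma\sigma}-\frac{1+o(1)}{K_\ve}\chi_\sigma+o(1)\chi_t=\frac{o(1)(1+|\chi|)}{K_\ve}.
\]
Moreover
\begin{equation}\label{Ls}
(K_\ve\partial_t^2+\partial_\sigma^2)s=-E'\mathcal F-E''(K_\ve w^2+\chi^2)=o(1)/\varrho,
\end{equation}
so $\mathcal Ms\le-1/(2K_\ve)$. With $L=(1+\sup_{\Omega_1}|\chi|)/2$, the functions $\pm\chi-Ls$ have no interior maximum. Since $|\chi|\le C$ on $\partial\Omega_1$, this gives $|\chi|\le C$.

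Finally, consider $\chi-c\tau(t_1)(t-t_1)+Ls$ with a large constant $L$. It is nonnegative on $I$ by \eqref{Zb}, on the wall, and on $s=s_1$. It has no interior minimum. By \eqref{bchi} it has a positive outward derivative on $\Gamma$. This proves \eqref{low}.
\end{proof}

By Lemma \ref{lip} and \eqref{Zb}, $\chi\ge c$ in a fixed neighborhood of $S$. There \eqref{bc} gives $\Psi_\Gamma'\ge c$. Moving vertically to $\Gamma$ and then along $\Gamma$ to $S$, we obtain
\begin{equation}\label{nearS}
\Psi_\Gamma'\ge c,\qquad 1-\Psi\ge c\operatorname{dist}(\cdot,S)\qquad\text{in a fixed neighborhood of }S .
\end{equation}

\subsection{Second derivatives on the shock}

\begin{lemma}\label{second}
On $\Gamma\setminus\{S\}$ we have $|\Psi_\Gamma''|\le C/(1-\Psi_\Gamma)$.
\end{lemma}

\begin{proof}
Extend $b_1,b_2$ to smooth functions of $(t,s)$ near $\Gamma$. The function $y=b_1w-b_2\chi$ is bounded and vanishes on $\Gamma$. The expressions for $y_t$ and $y_\sigma$, together with \eqref{reg}, form a linear system for $D^2\psi$ with determinant $b_1^2+K_\ve b_2^2\ge c$. Hence $|D^2\psi|\le C(1+|\nabla y|)$. Differentiating \eqref{reg} and using \eqref{rho} and \eqref{Ls}, we find
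\[
|K_\ve y_{tt}+y_{\sigma\sigma}|\le C\big(|\nabla y|+\varrho^{-1}\big).
\]
Let $d(t,s)$ be a smooth defining function of $\Gamma$, positive in $\Omega$, and fix $(t_*,s_*)\in\Gamma$. If $s_*$ is bounded below, the operator is uniformly elliptic near this point. The usual barrier $C\big(1-e^{-C'(d+|(t-t_*,s-s_*)|^2)}\big)$ then gives $|\nabla y(t_*,s_*)|\le C$.

If $s_*$ is small, let $R=cs_*$, with $c$ so small that the set $\{0<d<R,\ |t-t_*|<R\}$ lies in $s>s_*/2$. On this set consider
\[
v=\frac{2d}R-\frac{d^2}{R^2}+\frac{(t-t_*)^2}{R^2}.
\]
Here $|d_\sigma|\ge c$ and $K_\ve$ is small. By \eqref{Ls}, $K_\ve v_{tt}+v_{\sigma\sigma}\le-cR^{-2}$, while $|\nabla v|+\varrho^{-1}\le C/R$. Also $v\ge1$ on the part of the boundary off $\Gamma$. Thus $|y|\le Cv$, and $|\nabla y(t_*,s_*)|\le C/s_*$.

It follows that $|D^2\psi|\le C/s$ on $\Gamma$. Now differentiate $\Psi_\Gamma'=(wt_\xi+\chi s_\xi)/(1-E'\chi)$ and use $1-\Psi_\Gamma\le Cs$.
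\end{proof}

\subsection{Limits as $\ve\to0$}

Take a sequence of such solutions with $\ve\to0$, along which $\omega$ and $\tw$ converge. By Lemma \ref{lip}, a subsequence converges uniformly, together with $E$ and the curves $\Gamma_\pm$. By Lemma \ref{second} and the $W^{2,4}$ estimates for the Dirichlet problem, it converges in $C^1$ on compact subsets of $\overline\Omega\cap\{s>0\}$.

The conormal flux in \eqref{hod} jumps by $O(\ve)$ across $I$, and \eqref{hod} is linear in $\nabla\psi$. Hence the limit is a Lipschitz weak solution of \eqref{hod} in $\Omega\cup I\cup\TT$, and it satisfies \eqref{BC}. It remains a weak solution when it is extended by zero across $\Gamma_-$. The inequalities $w\ge0$ in $\TT$, \eqref{Zb} and \eqref{low} pass to the limit.

\begin{lemma}\label{limit}
Every such limit has $\tau>0$ on $(0,t_S]$.

Suppose in addition that $\omega\to0$ and $C_N\delta\to0$. Then the limit $\psi^0$ depends only on $\lim\tw$. It satisfies $\psi^0<1$ except at $S$, and $(\psi^0_\Gamma)'>0$ on $[0,\xi_S)$. For some $s_2\in(0,s_1)$, we have $\psi^0_t>0$ on $\overline\Omega\cap\{s=s_2\}$.
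\end{lemma}

\begin{proof}
The Hopf lemma holds on the subsonic side of a segment of $\sigma=0$, even though $K$ vanishes there. A barrier at $(t_*,0)$ is $e^{C(\sigma-(t-t_*)^2)}-1$.

\smallskip
\emph{Positivity.} Suppose that $\tau=0$ on $(0,t_1)$. Since $\chi\ge0$ in $\TT$, $\psi$ vanishes below this segment. Test \eqref{hod} with a nonzero function $\varphi(t)\ge0$ supported in $(0,t_1)$. Then $\int q\psi_\sigma\varphi\,dt$ is Lipschitz in $\sigma$ and zero for $\sigma<0$. Hence $\int\psi\varphi\,dt=O(\sigma^2)$, which contradicts the Hopf lemma.

\smallskip
\emph{Uniqueness.} The function $\psi^0$ solves the Tricomi equation $\sigma\psi_{tt}+\psi_{\sigma\sigma}=0$. The wave front set of a solution is a union of null bicharacteristics \cite[Theorem 26.1.1]{Ho}. Each bicharacteristic over $I\cup\TT$ projects onto a cusped curve with vertex on $I$. One branch of this curve crosses $\Gamma_-$ into the region where $\psi^0=0$. So $\psi^0$ is smooth near $I$.

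Let $\psi$ be the difference of two limits, so that $\psi(S)=0$. The proof of Lemma \ref{comp} applies with $\ve=0$ below any line $\sigma=\mathrm{const}<0$. Apply it to a constant minus a mollification of $\psi$ in $t$. This gives $\max_{\overline\TT}\psi\le\max_{\bar I}\psi$. A positive maximum of $\psi$ would thus be attained on $I$, where $\psi_\sigma=0$ by smoothness. This contradicts the Hopf lemma. The same holds for $-\psi$, so $\psi=0$.

\smallskip
\emph{Strict inequalities.} The inequality $\psi^0<1$ follows from \eqref{nearS}, $\tau'\ge0$, $\chi\ge0$ in $\TT$, and the strong maximum principle.

By uniqueness, $\psi^0$ is also a limit of the solutions in Lemma \ref{start}. For these, $(\log F)_{\bar\zeta}$ is locally bounded in $s>0$, and $\Im\log F$ is bounded and has smooth boundary values. So $\log|F|$ has uniformly bounded oscillation on compact subsets of $\overline\Omega\cap\{s>0\}$. As $\psi^0$ is not constant, its gradient does not vanish there, and the statements on $\arg F$ pass to the limit. In particular $(\psi^0_\Gamma)'>0$.

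By \eqref{low}, $\chi>0$ on $\overline\Omega\cap\{t\ge t_0/4,\ 0<s\le2s_2\}$ for small $s_2$. This set is connected and meets $\Gamma$, where $-\pi/2<\arg F<0$. Hence $-\pi/2\le\arg F<0$ on it, and $w\ge0$ there. For $t_*<t_0/2$, the function $\psi^0(2t_*-t,\sigma)-\psi^0(t,\sigma)$ is nonnegative on the boundary of $\{0<t<t_*,\ \sigma>0\}$, hence also inside. So $w\ge0$ on $t=t_*$. Thus $w\ge0$ for $s\le2s_2$. The strong maximum principle, the Hopf lemma on the wall and \eqref{bc} give $w>0$ on $s=s_2$.
\end{proof}

\begin{lemma}\label{improve}
There is $N_0$, depending only on $\gamma$ and $\Lambda$, with the following property. For any $N$, if $\delta,\omega,\ve$ are small enough, then $\Psi$ satisfies {\rm(A1)--(A3)} with $N_0$ in place of $N$, and $\tau'/\sqrt t>0$ on $\bar I$.
\end{lemma}

\begin{proof}
If not, there is a sequence with $\ve,\omega,C_N\delta\to0$ that violates the conclusion with $N_0\to\infty$. A subsequence converges to some $\psi^0$. Lemma \ref{lip}, \eqref{nearS} and Lemma \ref{limit} give (A1)--(A3) with a fixed constant along this subsequence.

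Far enough along it, $w>0$ on $s=s_2$, and $w\ge0$ on the rest of the boundary of $\Omega\cap\{s<s_2\}$. By \eqref{Phi}, $\Phi_0$ is a positive strict supersolution for $\LL-V$. Hence $w>0$ in that domain. Suppose that $w=0$ at a point of $I$. There $\ell=0$, so $w_\sigma$ does not jump. The Hopf lemma gives $w_\sigma^+>0$, while Lemma \ref{comp} gives $w_\sigma^-\le0$. Thus $\tau'>0$ on $I$. At $S$ we use $\Psi_\Gamma'>0$, and at $B$ we use \eqref{Zb} and Lemma \ref{corner}. This is a contradiction.
\end{proof}

\section{Construction of the Iteration Map $\QQ$}\label{s7}

Fix $N=2N_0$. Then fix $\delta$ so that the preceding results hold for all small $\omega$ and $\ve$. Let $\alpha=\alpha_0/2$. Let $\mathcal X$ be the affine Banach space of functions $\Psi$ on $\Omega$ that vanish on the wall and the axis and satisfy $\Psi(S)=1$ and $e^{\nu\eta}\Psi\in C^{1,\alpha}(\overline\Omega)$.

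\subsection{Update of the entropy}
Let $\Psi\in\mathcal X$ have $\Psi_\Gamma'>0$, and put $G=E_\Gamma\circ\Psi_\Gamma^{-1}$. For $\lambda\in[0,1]$, define $E$ by
\begin{equation}\label{Edef}
E(0)=0,\qquad E'=\lambda\,\zeta_\ve\,(G'*\phi_\ve).
\end{equation}
Here $\phi_\ve\ge0$ is a mollifier of radius $\ve/2$. The cutoff $\zeta_\ve$ takes values in $[0,1]$, is supported in $[\ve,1-\ve]$, equals $1$ on $[2\ve,1-2\ve]$, and has $|\zeta_\ve'|\le2/\ve$.

Let $\Sigma$ be the set of $(\Psi,\lambda)\in\mathcal X\times[0,1]$ such that $\Psi$ extends to an $(N,\delta)$-admissible solution with this $E$. On $\Sigma$, \eqref{EG} and Lemmas \ref{second} and \ref{improve} give $0\le G'\le C\omega^4\psi$ and $|G''|\le C\omega^4/(1-\psi)$. Therefore
\begin{equation}\label{Esmall}
E'\le C\omega^4,\qquad |E''|\le\frac{C\omega^4}{1-\psi}.
\end{equation}
We take $\omega$ so small that $C\omega^4\le\delta/2$. This determines $M_*$.

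\subsection{Update of the stream function}
Given $(\Psi,\lambda)$ near $\Sigma$, define $E$ by \eqref{Edef} and $h$ by Lemma \ref{goursat}. Evaluate the coefficients and right sides of \eqref{regs} and \eqref{match} on $\Psi$. Let $\QQ_\lambda(\Psi)$ be the solution of the resulting linear problem in $\Omega$, with the conditions \eqref{BC}.

This problem differs from the model problem only where $\ve\le\Psi\le1-\ve$. That set lies in a compact set $\mathcal K$ which avoids the wall, the axis and $S$. Join the two problems linearly. Along the path, the Schauder estimates near $\mathcal K$ and Lemma \ref{lin} bound the solution in the norm of Lemma \ref{lin} and in $C^{2,\alpha}(\mathcal K)$, in terms of the data and the supremum of the solution. The maximum principle gives uniqueness, so the supremum can be dropped by compactness. The method of continuity then gives existence.

The space in Lemma \ref{lin} embeds compactly in that of $\mathcal X$. Hence $\QQ$ is continuous and locally compact. Its fixed points solve the regularized problem.

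\subsection{Fixed point of $\QQ$}

\begin{lemma}\label{fixed}
For every small $\ve$, the set $\Sigma$ contains a point with $\lambda=1$.
\end{lemma}

\begin{proof}
\emph{$\Sigma$ is compact.} On $\Sigma$, the set $\mathcal K$ can be chosen fixed, $E$ is bounded in every $C^m$, and $h$ is bounded in $C^1$. In the variables $(t,\eta)$, the principal part of \eqref{regs} is the Laplacian up to $o(1)$. Apply the $W^{2,4}$ estimates near $\mathcal K$, with \eqref{match} on $I$ and with the Dirichlet data of Lemma \ref{second} on $\Gamma$. They give a $C^{1,1/2}$ bound there. Lemma \ref{goursat}, the Schauder estimates and Lemma \ref{lin} then give precompactness in $\mathcal X$. The solutions in $\TT$ converge along with the data, by the bounds in the proof of Lemma \ref{goursat}. Conditions (A1)--(A4) are closed.

\emph{$\Sigma$ is relatively open in the set of fixed points.} By Lemma \ref{improve} and \eqref{Esmall}, a point of $\Sigma$ is $(N/2,\delta/2)$-admissible and has $\min\tau'/\sqrt t>0$. By the continuous dependence in Lemmas \ref{goursat} and \ref{lin}, all nearby fixed points are $(N,\delta)$-admissible.

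Thus $\Sigma$ has a neighborhood in $\mathcal X\times[0,1]$ on whose closure $\QQ$ is compact and has no other fixed points. By the homotopy invariance of the Leray--Schauder degree \cite{LS}, the degree of $\mathrm{Id}-\QQ_\lambda$ on the slices of this neighborhood is independent of $\lambda$. The map $\QQ_0$ is affine and has exactly one fixed point, by Lemma \ref{start}. This point belongs to $\Sigma$, by Lemma \ref{improve}. So the degree is $\pm1$.
\end{proof}

\section{Return to the Physical Plane}\label{s8}

We now prove Theorem \ref{main}. Fix $\omega$ and let $\ve\to0$ in Lemma \ref{fixed}. By \S\ref{s6}, a subsequence converges to a Lipschitz solution of \eqref{hod} and \eqref{BC}, with $\tau'\ge0$ and $c\le\Psi_\Gamma'\le C$. Since $|E-G|\le C\ve$ in \eqref{Edef}, the limit satisfies \eqref{couple}. In particular, $E$ is Lipschitz and strictly increasing on $[0,1]$.

\subsection{Absence of limit lines}
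We show that $\chi^2+Kw^2$ has a positive lower bound on each compact subset of $\overline\Omega\cup\overline\TT$ that avoids $\Gamma_-$ and stagnation.

In $\TT$ we have $\chi^2+Kw^2=Z_+Z_-\ge c\psi^2$. Suppose that $\psi=0$ at a point of $\overline\TT\setminus\Gamma_-$. By \eqref{Zb}, $D_-\psi\le C\psi$ locally in $s<0$. So $\psi$ vanishes on the $D_-$-characteristic from that point up to $I$. This curve is then a translate of $\Gamma_-$, and it reaches $I$ at some $t>0$. That contradicts $\tau>0$.

On the subsonic side of $I\cup\{S\}$, the bound follows from \eqref{low}. On $\Gamma$ it follows from $\Psi_\Gamma'\ge c$, and on the wall and the axis from the Hopf lemma.

Inside $\Omega$ we use the classical level set argument of Rad\'o. There $\psi$ solves an elliptic equation with $C^1$ principal coefficients and no zeroth-order term. By Hartman--Wintner \cite{HW}, near a critical point of value $m$, the function $\psi-m$ has alternating signs in at least four sectors. By the maximum principle, each component of $\{\psi>m\}$ or $\{\psi<m\}$ reaches a boundary point with the same strict inequality. But the boundary values increase along $I$, decrease along $\Gamma$ from $S$ to $H$, and vanish elsewhere. So each of the two inequalities holds on a single boundary arc, and the Jordan curve theorem excludes four alternating sectors. Hence $\nabla\psi\ne0$ in $\Omega$.

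\subsection{Univalence}
Define $\xx$ by \eqref{dx}. By Lemma \ref{lip}, it has a limit as $\eta\to\infty$, which we take as $O$. With this point added, the closed hodograph domain is a topological disc on which $\xx$ is continuous. By \eqref{dx} and \eqref{bc}, its boundary is mapped as follows.
\begin{itemize}
\item The axis goes to a horizontal segment from $H$ to $O$, with $H$ to the left of $O$.
\item The wall goes to a segment $OP$ of inclination $\thw$.
\item $\Gamma_-$ goes to the single point $P$.
\item $\Gamma_+$ goes to a curve $\mathcal C$ from $P$ to $S$. Along it, and along every $D_+$-characteristic, $\psi$ increases strictly and $d\xx=e^{i\theta}(\sqrt{M^2-1}+i)\,d\psi/(\rho q)$.
\item $\Gamma$ goes to a curve $\mathcal S$ from $H$ to $S$, with $d\xx/d\xi=e^{i\beta}\Psi_\Gamma'/(\rho q\sin(\beta-\theta))$.
\end{itemize}
All these inclinations lie in $[0,\pi/2+\thw]$. Hence $x_1+x_2$ increases strictly along each of the two arcs $\mathcal S$ and $HO\cup OP\cup\mathcal C$. They are graphs over a common interval. The closed curve that they form has winding number $\pm1$ between the graphs and $0$ elsewhere.

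In the interior, $\xx$ is locally Lipschitz and its Jacobian is locally bounded below. A nonconstant map of locally bounded distortion is open and discrete and has positive local index \cite{Re}. So a point off the boundary curve has one preimage if its winding number is $1$, and has none otherwise. The value $-1$ does not occur. By openness, $\xx$ is injective in the interior, and its image is the open set $\DD$ between the graphs. On this connected image, $x_1+x_2$ takes every value between its values at $H$ and $S$. Therefore the two arcs meet only at their endpoints.

\subsection{Conclusion}
The inverse of $\xx$ is continuous on $\overline\DD\setminus\{P\}$, and its gradient is bounded away from $O$ and $P$. By Lemma \ref{forms}, $U$ solves \eqref{euler} in $\DD$. The slip condition holds because $\theta=0$ on $HO$ and $\theta=\thw$ on $OP$. On $\mathcal S$, the inclination, flow angle and pressure are those of \eqref{RH}. By \eqref{couple}, so is the entropy. A dilation makes $|OP|=1$, and Problem DS is solved.

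Property (i) has just been shown. Property (ii) follows from the formula for $d\xx/d\xi$, from $\beta_\xi<0$, and from \eqref{EG}. The sonic line is $\xx(\bar I)$, and $s$ is strictly monotone along $OP$, which gives (iii). The $D_+$-characteristics foliate $\TT$ and start on $\Gamma_-$. There the entropy is constant and $d\theta=-\sqrt{M^2-1}\,dq/q$, which gives (iv).

Finally, let $\omega\to0$. By \eqref{Esmall} and Lemma \ref{limit}, the solutions converge to the function $\psi^0$ with $\tw=\frac4{3\sqrt3}\lim\thw/\thd$. By \eqref{dx} and the bounds of Lemma \ref{lip},
\[
\frac{|HO|}{|OP|}\longrightarrow
\frac{\int_1^\infty\sigma\,|\psi^0_t(\tw,\sigma)|\,d\sigma}{\int_0^\infty\sigma\,\psi^0_t(0,\sigma)\,d\sigma}\in(0,\infty).
\]
This proves (v) and completes the proof of Theorem \ref{main}. \qed

\end{document}
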